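\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\Bad}{\mathfrak B}
\newcommand{\Kb}{\mathbf K_\beta}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ug}{\underline{\gamma}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1.}}
\newcommand{\case}[1]{\par\smallskip\noindent\textsc{Case #1.}}

\begin{document}

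\title[Ornstein--Zernike theory below $T_c$]{Ornstein--Zernike theory for finite range Ising models below $T_c$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ornstein--Zernike formula for the truncated two-point function $\langle\sigma_0;\sigma_x\rangle^+_\beta$ of every finite range Ising ferromagnet on $\Z^d$, $d\ge3$, at every $\beta>\beta_c$. The formula is uniform in the direction of $x$ and has relative error $O(1/|x|)$. The amplitude and the inverse correlation length are analytic in the direction, and the latter is a strictly convex norm. Together with the theorem of Campanino, Ioffe and Velenik for $\beta<\beta_c$, this gives Ornstein--Zernike behaviour at all non-critical temperatures in all dimensions $d\geq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ornstein--Zernike (OZ) theory \cite{OZ} predicts that, away from the critical point, pair correlations decay exponentially with a prefactor of order $|x|^{-(d-1)/2}$. Campanino, Ioffe and Velenik \cite{CIV1} proved this for finite range Ising ferromagnets at all temperatures above $T_c$. Below $T_c$ the prediction is false for the planar model. In dimensions $d\ge3$ it was known at very low temperatures \cite{BF}. In this paper we prove it for $d\ge3$ at all temperatures below $T_c$.

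\subsection{The model}
Let $d\ge3$. Let $J:\Z^d\to[0,\infty)$ be an even function with $J(0)=0$, whose support is finite and generates the group $\Z^d$. No other symmetry is assumed. The edge set is $\cE=\{uv:J(u-v)>0\}$. For $e=uv$ we write $\beta_e=\beta J(u-v)$ and $\sigma_e=\sigma_u\sigma_v$. The plus state $\mu=\langle\,\cdot\,\rangle^+_\beta$ is the infinite volume limit of the measures on $\pm1$ spins with weights $\exp\{\sum_e\beta_e\sigma_e\}$ and plus boundary conditions. Set $\beta_c=\inf\{\beta:\langle\sigma_0\rangle_\beta^+>0\}$.

The truncated two-point function and the inverse correlation length are
\[
G(x)=\langle\sigma_0\sigma_x\rangle^+_\beta-\langle\sigma_0\rangle^+_\beta\langle\sigma_x\rangle^+_\beta,
\qquad
\xi_\beta(x)=-\lim_{k\to\infty}\frac1k\log G([kx]).
\]
For $\beta<\beta_c$ these are the quantities studied in \cite{CIV1}. For $\beta>\beta_c$, too, the limit exists and is a norm on $\R^d$ (see Subsection~\ref{s:bad}). It is the support function of the convex body
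\[
\Kb=\{t\in\R^d:\ t\cdot x\le\xi_\beta(x)\ \text{for all }x\in\R^d\}.
\]

\subsection{The results}

\begin{bigthm}\label{A}
Let $d\ge3$ and $\beta>\beta_c$. There is a strictly positive real analytic function $\Psi_\beta$ on $\mathbb S^{d-1}$ such that, uniformly as $|x|\to\infty$,
\begin{equation}\label{oz}
G(x)=\frac{\Psi_\beta(x/|x|)}{|x|^{(d-1)/2}}\,e^{-\xi_\beta(x)}\bigl(1+O(|x|^{-1})\bigr).
\end{equation}
\end{bigthm}

\begin{bigthm}\label{B}
Let $d\ge3$ and $\beta>\beta_c$. Then $\partial\Kb$ is a real analytic hypersurface with strictly positive Gaussian curvature. Consequently $\xi_\beta$ is analytic on $\R^d\setminus\{0\}$ and its unit ball is strictly convex.
\end{bigthm}

Thus, for $d\ge3$, the assumption $\beta<\beta_c$ in the two main theorems of \cite{CIV1} can be replaced by $\beta\ne\beta_c$. Non-zero magnetic fields $h$ were treated by Ott \cite{Ott}. In particular the nearest neighbour model in $d\geq3$ obeys the OZ formula at every $(\beta,h)\ne(\beta_c,0)$ with $\beta>0$. The restriction on the dimension cannot be dropped: for the nearest neighbour model on $\Z^2$ the low temperature prefactor is of order $|x|^{-2}$ \cite{MW}. We claim nothing about non-planar models in $d=2$, and our constants are not uniform as $\beta\downarrow\beta_c$.

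\medskip
The OZ asymptotics at very low temperatures are due to Bricmont and Fr\"ohlich \cite{BF}. The non-perturbative theory of \cite{CIV1} has been extended to subcritical random cluster models \cite{CIV2,OV1}, to infinite range interactions above $T_c$ \cite{AOV}, and to the planar near-critical regime \cite{DM}. See \cite{OV2} for a survey.

The results closest to ours concern finite connections in supercritical nearest neighbour Bernoulli percolation in $d\ge3$. Aoun and Khettabi \cite{AK} recently proved the OZ formula for these. Fribergh and Hammond \cite{FH} proved it together with an exponential mass gap and analyticity. Both works use the independence of the edges, and the low temperature Ising model is raised as an open direction in \cite{AK}. Our proof shares with \cite{AK} the device of cutting a cluster at a place where it is thin, found by the pigeonhole principle.

Exponential decay of $G$ for all $\beta>\beta_c$ is a theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR}, which builds on the work of Pisztora \cite{Pi} and Bodineau \cite{Bo}. Shorter proofs of the results of \cite{Bo} and \cite{DGR} are given in \cite{Se} and \cite{GPPS}, respectively. We need one input of this kind, Proposition~\ref{p:input}. We include a proof, so that arbitrary $J$ is covered.

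\subsection{Probabilistic picture}
Take two independent samples of the plus state. Then $G(x)$ is proportional to the probability that $0$ and $x$ lie in one cluster of disagreements. We show that such a cluster is typically a thin tube, which splits into the steps of a directed random walk. The prefactor in \eqref{oz} comes from the $d-1$ transversal coordinates of this walk.

Two tools of the high temperature theory are missing. The first is the BK-type inequality, which factorizes the cost of a long connection into costs on a large scale $K$. We replace it by exchanging the spins in a box with those of a fresh sample. This costs a factor $e^{o(K)}$ unless the two samples disagree on a fat set. For $d\ge3$ a fat set has a boundary much larger than $K$, so its probability is much smaller than $e^{-K}$.

The second is exponential decay that is uniform over all subgraphs. This fails below $T_c$, since a subgraph can be critical. We prove instead that the interaction between two pieces of a cluster decays exponentially in the number of bottlenecks between them, whatever their shapes.

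\subsection{Organization of the paper}
Section~\ref{S:ren} represents $G$ as a sum over clusters and proves the mass gap, Theorem~\ref{t:gap}. Section~\ref{S:oz} derives an exact renewal equation and proves Theorems~\ref{A} and~\ref{B}. Section~\ref{S:cg} proves Proposition~\ref{p:input}.

Throughout, $\beta>\beta_c$ is fixed, and $c,C$ are positive constants which may change from line to line. We write $\Lambda_n(z)=\{u\in\Z^d:|u-z|_\infty\le n\}$ and $\Lambda_n=\Lambda_n(0)$. We fix an integer $R$ such that all edges have length at most $R$, and any two nearest neighbours of $\Z^d$ are joined by a path of at most $R$ edges staying within distance $R$ of both. We use standard facts about the FK representation and random currents, for which see \cite{Gr,DC}.

\section{Renormalization}\label{S:ren}

\subsection{The disagreement representation}
For a finite set $X\subset\cE$ let $\mu_X$ be the plus state with the couplings on $X$ set to zero. Its density with respect to $\mu$ is $q(X)^{-1}\exp\{-\sum_{e\in X}\beta_e\sigma_e\}$, where
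\[
q(X)=\mu\Bigl(\exp\Bigl\{-\sum_{e\in X}\beta_e\sigma_e\Bigr\}\Bigr).
\]
Let $\sigma,\sigma'$ be independent, both with law $\mu$ unless stated otherwise. Let $(\zeta_e)_{e\in\cE}$ be further independent Bernoulli variables with means $1-e^{-4\beta_e}$. An edge $e=uv$ is \emph{red} if $\zeta_e=1$ and $\sigma_u=\sigma_v=-\sigma'_u=-\sigma'_v$. We write $u\lra v$ if $u$ and $v$ are joined by a red path. This construction and the next lemma are forms of cluster swapping; see \cite{Sh,AHP,EHL}.

Let $\Delta=\{u:\sigma_u\ne\sigma'_u\}$. The sum $\sigma_e+\sigma'_e$ vanishes if $e$ has exactly one endpoint in $\Delta$, and equals $2\sigma_e$ otherwise. Hence, in finite volume and given $\Delta$, the restriction of $\sigma$ to $\Delta$ is a free Ising model with couplings $2\beta_e$, and the red edges are its FK edges. Since $2G(x)=\bE[(\sigma_0-\sigma_0')(\sigma_x-\sigma_x')]$, in finite volume we have
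\begin{equation}\label{red}
G(x)=2\,\bP(0\lra x),\qquad x\ne0.
\end{equation}
The inequality ``$\ge$'' passes to infinite volume at once. Equality will follow when we know that red clusters are finite.

For a finite set $A$ and a set $A'$ disjoint from it, let $\Sep(A,A')$ be the event that the red clusters of the vertices of $A$ are finite and avoid $A'$.

\begin{lem}\label{l:swap}
Let $\sigma,\sigma'$ both have law $\mu_X$. If $f,g\ge0$ are bounded functions of the spins in $A$ and $A'$ respectively, then
\[
\bE\bigl[f(\sigma)g(\sigma)\one_{\Sep(A,A')}\bigr]\le\mu_X(f)\,\mu_X(g).
\]
\end{lem}

\begin{proof}
Setting $\zeta=0$ on $X$ enlarges $\Sep$, so we may do this. In the local weights of the spins and the red edges, an edge $e\notin X$ inside $\Delta$ contributes $e^{-2\beta_e}(e^{4\beta_e}-1)\one_{\sigma_e=1}$ if it is red and $e^{-2\beta_e}$ if it is not. An edge leaving $\Delta$ contributes $1$. So exchanging $\sigma$ and $\sigma'$ on the red clusters of the vertices of $A$ is a measure preserving involution of $\Sep$. It turns $f(\sigma)g(\sigma)$ into $f(\sigma')g(\sigma)$. Now drop the indicator.
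\end{proof}

\subsection{Bad blocks}\label{s:bad}
Couple $\sigma$ and $\sigma'$ with their usual FK configurations $\omega$ and $\omega'$, with edge parameters $1-e^{-2\beta_e}$. Given $\sigma$, the edges of $\omega$ are independent. Given $\omega$, infinite clusters have spin $+$, and each finite cluster has the spin $\chi_v$ of its lexicographically first vertex $v$, where the $\chi_v$ are independent fair signs. A vertex $u$ \emph{has an $n$-arm} in $\omega$ if it is connected to the complement of $\Lambda_n(u)$.

Let $L$ be a large square integer. The \emph{block} $b\in\Z^d$ is $B_b=Lb+[0,L)^d$. Two blocks are \emph{adjacent} if $|b-b'|_1=1$ and \emph{$*$-adjacent} if $|b-b'|_\infty=1$. Components and $*$-components of sets of blocks are defined accordingly.

Call $b$ \emph{good for $\omega$} if some vertex of $B_b$ has a $\sqrt L$-arm, and all vertices of $\Lambda_{3L}(Lb)$ with a $\sqrt L$-arm are connected to each other inside $\Lambda_{4L}(Lb)$. Their cluster is the \emph{giant} of $b$. Adjacent good blocks have the same giant. Call $b$ \emph{bad} if one of the following holds:
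\begin{itemize}
\item $b$ is not good for $\omega$, or not good for $\omega'$;
\item both giants have spin $+$, and a red path joins $B_b$ to the complement of $\Lambda_{2L}(Lb)$.
\end{itemize}
This event is determined by $(\sigma,\sigma',\omega,\omega',\zeta)$ in $\Lambda_{4L}(Lb)$ and is increasing in $\zeta$. Let $\Bad$ be the set of bad blocks.

\begin{pro}\label{p:input}
The event $\{b\in\Bad\}$ is contained in an event, determined by $(\omega,\omega',\chi,\chi',\zeta)$ in $\Lambda_{4L}(Lb)$, whose probability tends to $0$ as $L\to\infty$, uniformly in the FK boundary conditions for $\omega$ and $\omega'$ on $\Lambda_{10L}(Lb)$.
\end{pro}

The \emph{fill} of a finite set of blocks $\Gamma$ is the complement of the infinite component of $\Z^d\setminus\Gamma$. There is $C_d\ge3^d$ such that at most $C_d^n$ $*$-connected sets of $n$ blocks have a given block in their fill. Put $\eps=e^{-5}/C_d$. Any finite set of blocks contains a fixed fraction of blocks whose boxes $\Lambda_{11L}(Lb)$ are disjoint. By Proposition~\ref{p:input} and successive conditioning we can therefore fix $L>R$ so that
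\begin{equation}\label{peierls}
\bP(S\subset\Bad)\le\eps^{|S|}\qquad\text{for all finite }S.
\end{equation}
The same argument gives \eqref{peierls} in two more situations. First, $\sigma$ and $\sigma'$ may have laws $\mu_X$ and $\mu_{X'}$, provided $X\cup X'$ does not touch the boxes $\Lambda_{10L}(Lb)$, $b\in S$. Second, different blocks of $S$ may be tested with different independent copies of $(\sigma',\omega',\zeta)$. By \eqref{peierls}, all $*$-components of $\Bad$ are almost surely finite.

\begin{lem}\label{l:fill}
Let $\Bad'$ be a set of blocks with finite $*$-components. A finite $*$-connected set $S$ which meets no infinite component of $\Z^d\setminus\Bad'$ lies in the fill of one $*$-component of $\Bad'$.
\end{lem}

\begin{proof}
Add to $S$ the components of $\Z^d\setminus\Bad'$ which it meets, and all blocks adjacent to these components. The resulting set $S'$ is finite and $*$-connected. The blocks of $S'$ adjacent to the infinite component of $\Z^d\setminus S'$ belong to $\Bad'$, and their fill contains $S$. For any finite $*$-connected $S'$ these blocks form a $*$-connected set \cite[Lemma~2.1]{DP}, \cite{Ti}.
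\end{proof}

In an infinite component of $\Z^d\setminus\Bad$ both giants are infinite, and so have spin $+$. Such a component therefore meets no connected red set of diameter larger than $4L$. By Lemma~\ref{l:fill}, every finite connected red set of diameter larger than $4L$ lies in the fill of a $*$-component of $\Bad$. By \eqref{peierls}, the diameter of the red cluster $\cC$ of $0$ has an exponential tail.

In particular the finite volume laws of $\cC$ converge in total variation, and \eqref{red} holds in infinite volume. The event that $0$ and $x$ are joined by a red path on which $\sigma=+$ has probability $G(x)/4$ and is increasing in $(\sigma,-\sigma',\zeta)$. By the FKG inequality $G/4$ is supermultiplicative. Hence $\xi_\beta$ exists, is a norm, and
\begin{equation}\label{apriori}
G(x)\le4e^{-\xi_\beta(x)}\le4e^{-t\cdot x}\qquad(t\in\Kb).
\end{equation}

In geometric arguments we identify a set of blocks with the union of their closures in $\R^d$. The topological boundary of the fill of $\Gamma$ is then contained in $\Gamma$. In particular, \emph{every half-line starting in the fill meets $\Gamma$.}

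\subsection{Irreducible links}
A \emph{link} $\gamma:u\to v$ is a finite connected set of edges with two distinct marked vertices $u,v$. Let $V(\gamma)$ be its vertex set, and $\bar\gamma$ the set of all edges with an endpoint in $V(\gamma)$. Write $\partial F$ for the set of vertices of odd degree in an edge set $F$. Define
\begin{equation}\label{weight}
\begin{split}
w(\gamma)&=2^{1-|V(\gamma)|}\sum_{F\subset\gamma,\ \partial F=\{u,v\}}\ \prod_{e\in F}\sinh2\beta_e\prod_{e\in\gamma\setminus F}(\cosh2\beta_e-1),\\
W(\gamma)&=w(\gamma)\,q(\bar\gamma)^2 .
\end{split}
\end{equation}

\begin{lem}\label{l:links}
On the event $\{0\lra x\}$ one can choose a random link $\gamma^*:0\to x$, contained in $\cC$, so that $2\,\bP(0\lra x,\ \gamma^*=\gamma)=W(\gamma)$ for all $\gamma:0\to x$. In particular $G(x)=\sum_{\gamma:0\to x}W(\gamma)$.
\end{lem}

\begin{proof}
We use the following coupling \cite{LW,ADTW}. Take an FK configuration with couplings $2\beta_e$, conditioned to connect $0$ to $x$. Choose uniformly a subgraph with boundary $\{0,x\}$, and keep each other open edge independently with probability $(1-1/\cosh2\beta_e)/\tanh2\beta_e$. The result is distributed as the trace of a random current with sources $\{0,x\}$. Apply this to the red edges, and let $\gamma^*$ be the resulting cluster of $0$. Its conditional law depends only on $\cC$, so it suffices to compute in a finite volume $\Lambda$.

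Let $Z$ be the plus partition function in $\Lambda$, and $Z'$ the one with the vertices $V=V(\gamma)$ deleted. Then $q(\bar\gamma)=2^{|V|}Z'/Z$. Let $z(\Delta)$ be the total weight of sourceless currents in $\Delta$, and $z^+(\Delta)$ the plus partition function with $\Delta$ deleted, both with couplings $2\beta_e$. The disagreement set equals $\Delta$ with probability $Z^{-2}2^{|\Delta|}z(\Delta)z^+(\Delta)$. The currents in $\Delta$ with sources $\{0,x\}$ and cluster $\gamma$ have total weight $2^{|V|-1}w(\gamma)z(\Delta\setminus V)$. Hence
\[
2\,\bP(0\lra x,\ \gamma^*=\gamma)=\frac{4^{|V|}w(\gamma)}{Z^2}\sum_{\Delta\supset V}2^{|\Delta\setminus V|}z(\Delta\setminus V)z^+(\Delta)=\frac{4^{|V|}w(\gamma)Z'^2}{Z^2}=W(\gamma).\qedhere
\]
\end{proof}

From now until the end of Section~\ref{S:oz} we fix $t\in\partial\Kb$, and constants may depend on $t$. We call $t\cdot z$ the \emph{height} of $z$, and we fix a vector $a$ with $J(a)>0$ and $t\cdot a>0$. For small $\kappa>0$ consider the convex cone
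\[
Y=\{z\in\R^d:\ t\cdot z\ge\kappa|z|\}.
\]
A vertex $y$ of $\gamma:u\to v$ is a \emph{cone point} if $t\cdot u<t\cdot y<t\cdot v$ and every edge of $\gamma$ is contained in $y+Y$ or in $y-Y$. A link without cone points is \emph{irreducible}.

\begin{thm}\label{t:gap}
For every sufficiently small $\kappa>0$ there are $C,\nu>0$ such that, for all $x\neq0$,
\[
\sum_{\gamma:0\to x\ \mathrm{irreducible}}W(\gamma)\le Ce^{-t\cdot x-\nu|x|}.
\]
\end{thm}

The proof occupies the rest of the section. By \eqref{apriori} we may assume that $t\cdot x\ge\xi_\beta(x)/2$ and that $|x|$ is large.

\subsection{Factorization over slabs}
For a large scale $K$ set
\begin{align*}
\Sigma_j&=\{z:(j-1)K\le t\cdot z<jK\},\\
\Sigma_j^\circ&=\{z:(j-1)K+K^{4/5}\le t\cdot z\le jK-K^{4/5}\}.
\end{align*}
Given $M\ge1$ and a lattice point $z_j\in\Sigma_j^\circ$, let $A_j=\Lambda_{MK}(z_j)\cap\Sigma_j^\circ$. Let $A_j^+$ be the $cK^{4/5}$-neighbourhood of $A_j$, with $c$ so small that $A_j^+$ is at distance more than $R$ from the complement of $\Sigma_j$. The following lemma is our substitute for the BK inequality.

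\begin{lem}\label{l:fact}
Fix $M\ge1$ and $\delta>0$, and let $K$ be large enough. Let $N\geq1$ and $I\subset\{1,\dots,N\}$, and let points $z_j$, $j\in I$, be given. Let $E_j$ and $F$ be events determined by $(\sigma,\sigma',\omega,\omega',\zeta)$ in $A_j$ and outside $\bigcup_{j\in I}A_j^+$, respectively. If $\bP(E_j)\le p\le e^{-K^{9/10}}$ for all $j\in I$, then
\[
\bP\Bigl(F\cap\bigcap_{j\in I}E_j\Bigr)\le2^N\,\bP(F)\bigl(e^{K^{9/10}}p\bigr)^{|I|-\delta N}+e^{-3KN}.
\]
\end{lem}

\begin{proof}
For each $j\in I$ take a fresh copy $(\sigma^j,\omega^j,\zeta^j)$ of $(\sigma',\omega',\zeta)$, and consider the red edges and the bad set $\Bad_j$ of the pair $(\sigma,\sigma^j)$. Let $U_j$ be the set of vertices of $A_j^+$ whose red cluster meets both $A_j$ and the complement of $A_j^+$. Call $j$ \emph{thin for $\sigma$} if $|U_j|\le K^{8/5}$. Define thinness for $\sigma'$ in the same way, with further fresh copies.

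\step1 \emph{Thin indices factorize.} Let $\Sep_j$ be the event $\Sep(A_j,\Z^d\setminus A_j^+)$ for the pair $(\sigma,\sigma^j)$, and let $s_j(\sigma)=\bP(\Sep_j\mid\sigma)$. This function depends only on the spins within distance $R$ of $A_j^+$.

If $j$ is thin, then one of the layers $\{iR<\mathrm{dist}(\cdot,A_j)\le(i+1)R\}$ inside $A_j^+$ contains at most $CK^{4/5}$ vertices of $U_j$. Setting $\zeta^j=0$ on all edges at these vertices produces $\Sep_j$. Summing over the possible sets of such vertices, we get
\[
\bP(j\text{ is thin for }\sigma\mid\sigma)\le(CK^d)^{CK^{4/5}}s_j(\sigma)\le e^{K^{9/10}/2}s_j(\sigma).
\]
Given $(\sigma,\sigma')$, the events $F$, $E_j$ and all the thinness events are independent. Let $g$ and $f_j$ be the conditional probabilities of $F$ and $E_j$. They depend on the spins outside $\bigcup A_j^+$ and in $A_j$, respectively. Lemma~\ref{l:swap} says that $\mu(f s_jh)\le\mu(f)\mu(h)$ whenever $f\geq0$ depends on the spins in $A_j$ and $h\geq0$ on those outside $A_j^+$. Apply this in $\sigma$ and then in $\sigma'$, for one $j$ after another. For $I'\subset I$ we obtain
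\[
\bE\Bigl[g\prod_{j\in I'}f_j\,s_j(\sigma)s_j(\sigma')\Bigr]\le\bP(F)\prod_{j\in I'}\bP(E_j).
\]
Sum over the possible sets $I'$ of indices that are thin for both $\sigma$ and $\sigma'$. Those with $|I'|\ge|I|-\delta N$ give the first term in the lemma. It remains to show that
\begin{equation}\label{fat}
\bP(\text{more than $\delta N/2$ indices are not thin for }\sigma)\le\tfrac12e^{-3KN}.
\end{equation}

\step2 \emph{An index that is not thin forces many bad blocks.} Let $D_j(\rho)$ be the cube of blocks of radius $\rho$, in block units, centred at the block of $z_j$. Put $\rho_0=\lceil MK\rceil$. Suppose that $j$ is not thin. We claim that there are $\rho\in\{\rho_0,2\rho_0,4\rho_0,\dots\}$ and $S\subset\Bad_j\cap D_j(2\rho)$ such that
\begin{equation}\label{witness}
|S|\ge c\rho K^{1/15},\quad\text{and every $*$-component of $S$ has at least $\sqrt\rho$ blocks.}
\end{equation}
Each cluster contributing to $U_j$ has diameter at least $cK^{4/5}$. It therefore lies in the fill of a $*$-component $\Gamma$ of $\Bad_j$ with at least $cK^{4/5}$ blocks. These fills cover at least $cK^{8/5}$ blocks of $D_j(\rho_0)$. By the isoperimetric inequality in a cube $D$, if the fill of $\Gamma$ has $v\le|D|/2$ blocks in $D$, then $|\Gamma\cap D|\ge cv^{(d-1)/d}$.

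\case1 Each of these fills covers at most half of $D_j(\rho_0)$. Take $\rho=\rho_0$. Since $(d-1)/d\ge2/3$, the components have together at least $c(K^{8/5})^{2/3}=cK^{16/15}$ blocks in $D_j(\rho)$.

\case2 The fill of some $\Gamma$ covers more than half of $D_j(\rho_0)$. Keep only this $\Gamma$. Let $\rho=2^i\rho_0$ be the first radius at which its fill covers at most half of $D_j(\rho)$. The fill has at least $c\rho^d$ blocks there, so $|\Gamma\cap D_j(\rho)|\ge c\rho^{d-1}\ge c\rho^2$.

\smallskip
In both cases intersect the components with $D_j(2\rho)$, and let $S$ be the union of the resulting $*$-connected pieces that meet $D_j(\rho)$. Each piece is a whole $\Gamma$ or has at least $\rho$ blocks. This proves \eqref{witness}.

\step3 \emph{Proof of \eqref{fat}.} Choose $(\rho_j,S_j)$ as above for every index that is not thin. Going through the radii in decreasing order, select disjoint cubes $D_j(2\rho_j)$ such that the corresponding cubes $D_j(4\rho_j)$ contain the points $z_i$ of all these indices. The points $z_i$ lie in distinct slabs, so $D_j(4\rho_j)$ contains at most $C\rho_j/K$ of them. On the event in \eqref{fat}, the selected sets $S_j$ are thus disjoint and have total size at least $c\delta NK^{16/15}$.

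For given $j$ and $\rho$, the number of sets $S\subset D_j(2\rho)$ of size $n$ satisfying \eqref{witness} is at most $(C\rho^d)^{n/\sqrt\rho}(2C_d)^n\le(4C_d)^n$. By \eqref{peierls}, the probability in \eqref{fat} is at most
\[
e^{-c\delta NK^{16/15}}\Bigl(1+\sum_\rho\ \sum_{n\ge c\rho K^{1/15}}(4eC_d\eps)^n\Bigr)^N\le2^Ne^{-c\delta NK^{16/15}}.
\]
For large $K$ this gives \eqref{fat}.
\end{proof}

\subsection{Necks}
A point $y\in\Z^d$ is an \emph{$r$-neck} of a set $V$ if
\begin{equation}\label{neck}
|z-y|\le r\bigl(1+|t\cdot(z-y)|\bigr)\qquad\text{for all }z\in V.
\end{equation}
It is then an $r$-neck of every subset of $V$. Put $N=\lfloor t\cdot x/K\rfloor$. Call $V$ \emph{slender} if at least $N/4$ of the slabs $\Sigma_j$ with $N/4\le j\le3N/4$ contain an $r$-neck of $V$.

\begin{lem}\label{l:necks}
There are $K,r,\nu>0$ such that $\bP(0\lra x,\ \cC\text{ is not slender})\le Ce^{-t\cdot x-\nu|x|}$ for all large $x$ with $t\cdot x\ge\xi_\beta(x)/2$.
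\end{lem}

\begin{proof}
We choose $\delta$, then $M$, then $K$. On $\{0\lra x\}$ let $\Gamma$ be a $*$-component of $\Bad$ whose fill contains $\cC$. By \eqref{peierls} we have $|\Gamma|\le KN$ outside an event of probability $e^{-3KN}$, and we assume this bound from now on.

We use the discrete maximal inequality: if $n_i\ge0$, then at most $3\lambda^{-1}\sum_in_i$ indices $j$ satisfy $\sum_{|i-j|\le k}n_i>\lambda(2k+1)$ for some $k\ge0$.

\step1 \emph{Most slabs are crossed locally.} Let $n_i$ be the number of $b\in\Gamma$ with $Lb\in\Sigma_i$. Call $j\in\{1,\dots,N\}$ \emph{light} if
\[
\sum_{|i-j|\le k}n_i\le\frac{3K}{\delta}(2k+1)\qquad\text{for all }k\ge0.
\]
At most $\delta N$ indices are not light.

Let $j$ be light. Every point of the fill in $\Sigma_j$ is within distance $K$ of $\Gamma$. Otherwise the fill would contain a ball of radius $K$ around this point. Parallel half-lines orthogonal to $t$ starting in the ball would then meet $cK^{d-1}$ different blocks of $\Gamma$, in a bounded number of slabs around $\Sigma_j$. As $d\ge3$, this contradicts lightness for large $K$.

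Since $\Gamma$ is connected and long, it has at least $cK$ blocks within distance $2K$ of each such point. By lightness, the part of the fill in $\Sigma_j$ contains at most $C/\delta$ points at mutual distances $10K$ or more. It is therefore covered by $C/\delta$ balls of radius $10K$. Hence every red path of $\cC$ inside $\Sigma_j$ has diameter at most $MK$, where $M=C/\delta$ does not depend on $K$.

A red path from $0$ to $x$ crosses $\Sigma_j^\circ$. So for each light $j$ there is a vertex $z_j\in\cC\cap\Sigma_j^\circ$ for which the event
\[
E_j=\{\text{a red path in $A_j$ joins $z_j$ to some $v$ with }t\cdot(v-z_j)\ge K-3K^{4/5}\}
\]
occurs. For a fixed $z_j$, \eqref{red} and \eqref{apriori} give $\bP(E_j)\le p:=C(MK)^de^{-K+3K^{4/5}}$.

\step2 \emph{Most slabs are crossed only once.} Let $H_j=\{z:t\cdot z=(j-\frac12)K\}$. Half-lines orthogonal to $t$ from $0$ and from $x$ meet $\Gamma$. Being connected, $\Gamma$ therefore meets $H_1,\dots,H_N$. Call $j$ \emph{single} if it is light and all of $\Gamma\cap H_j$ is within sup-distance $2MK$ of $z_j$.

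Let $I$ be the set of light indices, and $I'$ the set of those that are light but not single. For $j\in I'$ choose a block $b_j\in\Gamma$ containing a point of $H_j$ at sup-distance more than $2MK$ from $z_j$. A $*$-path of $\lceil c_1K\rceil$ distinct bad blocks starts at $b_j$. Here $c_1=c_1(L,t)\le1$ is so small that the boxes $\Lambda_{4L}(Lb)$ along any such path lie in $\Sigma_j\setminus A_j^+$. Let $F$ be the event that such paths exist for all $j\in I'$. For fixed $b_j$, \eqref{peierls} gives $\bP(F)\le e^{-c_1K|I'|}$.

The data $(I,I',(z_j),(b_j))$ take at most $K^{CN}$ values. To see this, walk around a spanning tree of $\Gamma$ and record every $K$-th block. There are at most $K^{CN}$ possible records. Given the record, the $z_j$ and $b_j$ are at most $2N$ objects chosen among $CK^dN$, and each determines its own index.

Now take $\delta=c_1/1600$. By Lemma~\ref{l:fact}, the probability that $|I'|\ge N/400$ is at most
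\[
K^{CN}\Bigl(2^Ne^{-c_1KN/400}\bigl(e^{K^{9/10}}p\bigr)^{(1-2\delta)N}+e^{-3KN}\Bigr)\le e^{-(1+c_1/1000)KN}
\]
for large $K$. We fix such a $K$. This bound has the required form. It remains to show that $\cC$ is slender if at most $N/200$ indices are not single.

\step3 \emph{From single slabs to necks.} By the maximal inequality, at least $N/4$ indices $j\in[N/4,3N/4]$ have the following property: for each $k\ge0$, at most $(2k+1)/10$ indices in $[j-k,j+k]\cap[1,N]$ are not single. Such a $j$ is single. We show that $z_j$ is a neck.

Let $z\in\Gamma$ and $k=1+\lceil|t\cdot(z-z_j)|/K\rceil$. If $k>N/10$, then $|z-z_j|\le Ck$, because $|\Gamma|\le KN$. Otherwise there are single indices $j^-\in[j-2k,j-k)$ and $j^+\in(j+k,j+2k]$. Since $j$ is light, the part of $\Gamma$ between $H_{j^-}$ and $H_{j^+}$ meets at most $Ck$ blocks. It contains a curve from $z$ to one of $H_{j^\pm}$, and curves from $H_j$ to each of $H_{j^\pm}$. As $\Gamma$ meets each of these three hyperplanes in a set of bounded diameter, again $|z-z_j|\le Ck$.

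So \eqref{neck} holds with $y=z_j$ and $V=\Gamma$, for a constant $r$. If a point of the fill violated it, then so would a whole half-line orthogonal to $t$ starting at that point. This half-line meets $\Gamma$, a contradiction. Thus $z_j$ is an $r$-neck of the fill, and hence of $\cC$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:gap}}
By Lemmas~\ref{l:links} and~\ref{l:necks}, the links $0\to x$ that are not slender have total weight at most $Ce^{-t\cdot x-\nu|x|}$. Let $\mathcal W$ be the total weight of the slender irreducible ones. We bound $\mathcal W$ by a local surgery, in the spirit of \cite{CIV1,CIV2}.

Fix a large constant $H$, and let $U=\{z\in\Z^d:H\le t\cdot z\le2H,\ |z|\le r(1+2H)\}$. There is a finite connected edge set $T^+$ whose vertices include $0$ and $U$, and all of whose vertices other than $0$ have positive height. Indeed, follow $0,a,2a,\dots$ up to height $H$, and join the endpoint to each point of $U$ by a path close to the straight segment. Put $T=T^+\cup(-T^+)$.

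A slender link $\gamma$ has $m=\lfloor c|x|\rfloor$ necks whose heights differ from each other, from $0$ and from $t\cdot x$ by more than any prescribed constant. Select $k$ of them. At each selected neck $y$, delete all edges with an endpoint in $\{z:|t\cdot(z-y)|<H\}$, and add $y+T$. The endpoints of deleted edges outside this slab lie in $y\pm U$. So the result is again a link $\gamma':0\to x$. It differs from $\gamma$ only in disjoint balls, of a constant radius $\rho$, around the selected necks. We need three facts.

First, $W(\gamma')\ge c^kW(\gamma)$. Changing one edge of $X$ changes $q(X)$ by a bounded factor. As for the sum in \eqref{weight}, the deleted part of $F$ near $y$ has its boundary in $(y+U)\cup(y-U)$. We replace it, modulo $2$, by a subgraph of $y+T$ with the same boundary. This map is at most $C^k$-to-one and changes each term by a factor at most $C^k$.

Second, if $\kappa$ is small, every selected neck $y$ is a cone point of $\gamma'$. Indeed, $y$ is an $r'$-neck of $\gamma'$ for a constant $r'$. The heights of the other vertices differ from that of $y$ by at least a positive constant. No edge joins a vertex below $y$ to one above $y$.

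Third, if $\gamma$ is irreducible and $\kappa\le1/(4r)$, then $\gamma'$ has at most $Ck$ cone points. Suppose that the height of a cone point $y'$ of $\gamma'$ differs from those of all selected necks by more than a large constant. Then $y'\in V(\gamma)$. By \eqref{neck}, each of the balls of radius $\rho$ lies in $y'+Y$ or in $y'-Y$. So $y'$ is a cone point of $\gamma$, which is impossible. By \eqref{neck} again, all cone points of $\gamma'$ are thus within bounded distance of the selected necks.

By the last two facts, a given $\gamma'$ arises from at most $C^k$ choices of an irreducible $\gamma$ and of the selected necks. Therefore
\[
\binom mk c^k\,\mathcal W\le C^kG(x)\le4C^ke^{-t\cdot x}.
\]
Since $\binom mk\ge(m/k)^k$, taking $k=\lfloor\delta'm\rfloor$ with $\delta'$ small finishes the proof. \qed

\section{Ornstein--Zernike formula}\label{S:oz}

Call a link $\gamma:u\to v$ \emph{left} if $V(\gamma)\subset v-Y$, \emph{right} if $V(\gamma)\subset u+Y$, and \emph{middle} if it is both. Cutting a link at its $m\ge1$ cone points gives
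\begin{equation}\label{split}
\gamma=\gamma_0\amalg\gamma_1\amalg\dots\amalg\gamma_m,
\end{equation}
where all pieces are irreducible, $\gamma_0$ is left, $\gamma_m$ is right, and the others are middle. Conversely, since $Y+Y\subset Y$, the cone points of any such concatenation are exactly its $m$ junctions. The weight $w$ is multiplicative under concatenation, by parity at the junctions. The factor $q(\bar\gamma)^2$ is not, and we deal with it first.

We fix $\kappa$ so small that Theorem~\ref{t:gap} holds and the displacements $v-u$ of middle links generate $\Z^d$. This is possible. For a large $k$, consider the paths consisting of $k$ steps $a$, a short path with displacement a coordinate vector, and $k$ more steps $a$. For small $\kappa$ these paths and the single step $a$ are middle links.

\subsection{Basic decoupling estimate}
For a concatenation \eqref{split} let $X_{i,j}=\bar\gamma_i\cup\dots\cup\bar\gamma_j$, with $X_{i,j}=\emptyset$ if $i>j$. For $i<j$ define
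\[
\Phi_{i,j}=\log\frac{q(X_{i,j})\,q(X_{i+1,j-1})}{q(X_{i,j-1})\,q(X_{i+1,j})}.
\]
This is a translation invariant function of $(\gamma_i,\dots,\gamma_j)$. By telescoping,
\begin{equation}\label{gibbs}
W(\gamma)=\prod_{i=0}^mW(\gamma_i)\prod_{i<j}e^{2\Phi_{i,j}}.
\end{equation}

\begin{lem}\label{l:dec}
Uniformly in the pieces, $0\le\Phi_{i,j}\le Ce^{-c(j-i)}$.
\end{lem}

\begin{proof}
We have $q(X)=\exp\{\sum_{e\in X}\beta_e\}\,\bP(\omega=0\text{ on }X)$. The FKG inequality gives $q(X\cup X')q(X\cap X')\ge q(X)q(X')$, and $q$ is decreasing by Griffiths' inequality. As $X_{i+1,j-1}\subset X_{i,j-1}\cap X_{i+1,j}$, it follows that $\Phi_{i,j}\ge0$.

\step1 \emph{Reduction to red paths.} Let $k=j-i$. Let $y_1,\dots,y_k$ be the junctions and $V$ the vertex set of $\gamma_i\amalg\dots\amalg\gamma_j$. The heights of consecutive junctions differ by at least $\kappa$, and $V\subset(y_l+Y)\cup(y_l-Y)$ for each $l$. Let $\Pi_l=\{z\in\R^d:|t\cdot(z-y_l)|\le R|t|_1\}$. No edge jumps over $\Pi_l$.

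Put $X=X_{i+1,j-1}$. Let $X^-$ and $X^+$ consist of the edges of $\bar\gamma_i\setminus X$ and $\bar\gamma_j\setminus X$, respectively, that do not touch $\Pi_{\lceil k/2\rceil}$. The number of edges omitted in this way is bounded, and is zero for large $k$. Let $A^\pm$ be the vertex set of $X^\pm$. Apply Lemma~\ref{l:swap} to $\mu_X$ and the functions $\exp\{-\sum_{e\in X^\pm}\beta_e\sigma_e\}$. This gives
\[
\frac{q(X\cup X^-\cup X^+)\,q(X)}{q(X\cup X^-)\,q(X\cup X^+)}\le\frac1{\widetilde\bP(\Sep(A^-,A^+))},
\]
where under $\widetilde\bP$ the configurations $\sigma$ and $\sigma'$ have laws $\mu_{X\cup X^-\cup X^+}$ and $\mu_X$. Red clusters are finite under $\widetilde\bP$, by absolute continuity. It therefore suffices to prove
\begin{equation}\label{goal}
\widetilde\bP(A^-\lra A^+)\le\min\{1-c,\ Ce^{-ck}\}.
\end{equation}

\step2 \emph{Gates.} Let $T$ be the finite $*$-connected set of blocks $b$ such that $\Lambda_{20L}(Lb)$ meets $V$. Under $\widetilde\bP$, the bound \eqref{peierls} holds for sets disjoint from $T$. Let $\mathcal O$ be the event that $T$ lies in the fill of a finite $*$-connected subset of $\Bad\setminus T$. Such a subset has at least $\max\{1,ck\}$ blocks, so $\widetilde\bP(\mathcal O)\le\min\{\frac14,Ce^{-ck}\}$.

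Let $\rho$ be a large constant. Say that $l$ is \emph{shut} if $\zeta=0$ on all edges touching the Euclidean ball of radius $\rho$ around $y_l$. This has a probability $p_0=p_0(\rho)>0$. Say that $l$ is \emph{bypassed} if some $z\in\Pi_l$ with $|z-y_l|\ge\rho$ lies in a $*$-connected subset of $\Bad\setminus T$ with at least $c_2|z-y_l|$ blocks. Here $c_2$ is a small constant independent of $\rho$.

Suppose that $\Pi_l$ separates $A^-$ from $A^+$, that $l$ is shut, that $\mathcal O$ fails and that $A^-\lra A^+$. We claim that $l$ is bypassed. Apply Lemma~\ref{l:fill} with $\Bad'=\Bad\cup T$ to the union of $T$ and the blocks visited by a red path from $A^-$ to $A^+$. This union lies in the fill of a $*$-component $\Gamma$ of $\Bad'$, and $\Gamma\supset T$ because $\mathcal O$ fails. The path visits $\Pi_l$ outside the ball. From there follow a half-line orthogonal to $t$, moving away from $y_l$. It meets $\Gamma$ at a point $z\in\Pi_l$ with $|z-y_l|\ge\rho$. By the cone property, $z$ is at distance at least $c|z-y_l|$ from $T$. Since $z$ is joined to $T$ within $\Gamma$, the claim follows.

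\step3 \emph{Few gates are bypassed.} Choose $k'\ge\max\{1,ck\}$ indices $l$ such that the slabs $\Pi_l$ separate $A^-$ from $A^+$ and are at mutual distances at least $3\rho$. The events that these indices are shut are independent.

Suppose that all indices in a subset $I$ of them are bypassed. Consider the distinct $*$-components of $\Bad\setminus T$ responsible for this, and assign each to one index that it bypasses. A component with $n\ge c_2\rho$ blocks meets at most $Cn/\rho$ of the slabs. So the components have at least $c_3\rho|I|$ blocks in total, with $c_3$ independent of $\rho$. There are at most $Cn^dC_d^n$ possible components of size $n$ for a given index. For large $\rho$, \eqref{peierls} gives
\[
\widetilde\bP(\text{all $l\in I$ are bypassed})\le e^{-c_3\rho|I|}\Bigl(1+\sum_{n\ge c_2\rho}Cn^d(eC_d\eps)^n\Bigr)^{|I|}\le(4e)^{-|I|}.
\]

Being shut is a decreasing event depending on $\zeta$ alone, whereas $\mathcal O$ and being bypassed are increasing in $\zeta$. By the Harris inequality, with probability at least $p_0/2$ a given index is shut and not bypassed, and $\mathcal O$ fails. This gives the first bound in \eqref{goal}.

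For the second, let $n=\lceil p_0k'/2\rceil$. At least $n$ indices are shut, except with probability $e^{-p_0k'/8}$. By the Harris inequality again, the probability that some $n$ indices are all shut and all bypassed is at most $\binom{k'}np_0^n(4e)^{-n}\le2^{-n}$. Together with Step~2, this proves \eqref{goal}.
\end{proof}

\subsection{Reduction to a renewal equation}
As in \cite{OV1}, positivity of the interaction allows us to pass to independent steps.

\begin{pro}\label{p:ren}
There are functions $g,f_L,f,f_R:\Z^d\to[0,\infty)$, all bounded by $Ce^{-t\cdot x-\nu|x|}$ for some $\nu>0$, such that
\begin{equation}\label{renewal}
G=g+\sum_{n\ge0}f_L*f^{*n}*f_R .
\end{equation}
The functions $f_L,f_R$ do not vanish identically. The support of $f$ lies in $Y\setminus\{0\}$ and generates $\Z^d$.
\end{pro}

\begin{proof}
Consider a string of consecutive pieces $\ug=(\gamma_0,\dots,\gamma_m)$, and let $W(\ug)$ be the weight of their concatenation. Place a \emph{bond} on each pair $i<j$, independently, with probability $1-e^{-2\Phi_{i,j}}$. The bond \emph{covers} the junctions between $\gamma_i$ and $\gamma_j$. Let $\pi(\ug)$ be the probability that all $m$ junctions are covered, and put $W^*(\ug)=\pi(\ug)W(\ug)$. By \eqref{gibbs}, $W^*(\ug)$ equals $\prod_iW(\gamma_i)$ times the sum of $\prod(e^{2\Phi_{i,j}}-1)$ over all sets of bonds covering every junction.

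In \eqref{gibbs} write $e^{2\Phi}=1+(e^{2\Phi}-1)$, expand, and cut at the uncovered junctions. This expresses $W(\gamma)$ as the sum, over all ways to cut \eqref{split} into consecutive substrings, of the product of their weights $W^*$.

Let $f(x)$ be the total $W^*$-weight of the non-empty strings of middle pieces with displacement $x$. Define $f_L$ in the same way for a left piece followed by any number of middle pieces, and $f_R$ for any number of middle pieces followed by a right piece. For $x\ne0$ let $g(x)$ be the $W$-weight of the irreducible links $0\to x$ plus the $W^*$-weight of the complete strings \eqref{split}. Put $g(0)=G(0)$. Then \eqref{renewal} follows from Lemma~\ref{l:links}. The claims on the supports hold because $W^*=W>0$ on single pieces.

For the decay, we first show that $\pi(\ug)\le Ce^{-cm}$. By Lemma~\ref{l:dec}, a bond of length $l$ is present with probability at most $\min\{1-c,Ce^{-cl}\}$. For a large constant $l_0$, the exponential Chebyshev inequality shows that the bonds longer than $l_0$ have total length at most $m/2$, except with probability $Ce^{-cm}$. These bonds then leave uncovered at least $m/(4l_0)$ junctions at mutual distances at least $2l_0$. Each such junction is, independently, not covered by a short bond with probability at least $c^{l_0^2}$. This proves the bound on $\pi$.

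In each of the four families, distinct strings have distinct concatenations. So the strings with $m\ge\delta|x|$ contribute at most $Ce^{-c\delta|x|}G(x)$, and \eqref{apriori} applies. For the others, Lemma~\ref{l:dec} gives $W(\ug)\le C^m\prod_iW(\gamma_i)$. By Theorem~\ref{t:gap} they contribute at most
\[
e^{-t\cdot x-\nu|x|/2}\sum_{m<\delta|x|}\Bigl(C\sum_{y\in\Z^d}e^{-\nu|y|/2}\Bigr)^{m+1}.
\]
It remains to take $\delta$ small and to decrease $\nu$.
\end{proof}

\subsection{The geometry of $\partial\Kb$}
We now prove Theorem~\ref{B}. Write $\hat h(z)=\sum_xh(x)e^{z\cdot x}$. The functions $\hat g,\hat f_L,\hat f,\hat f_R$ are holomorphic in the tube $|\operatorname{Re}z-t|<\nu$. For real $s$, the series $\hat G(s)$ converges in the interior of $\Kb$ by \eqref{apriori}, and diverges outside $\Kb$ by the definition of $\xi_\beta$. By \eqref{renewal}, near $t$ we thus have $\hat f<1$ in the interior of $\Kb$ and $\hat f\ge1$ outside $\Kb$. So $\hat f(t)=1$.

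Since $f$ is supported in $Y\setminus\{0\}$, we have $t\cdot\nabla\hat f(t)>0$. Hence near $t$ the boundary $\partial\Kb$ is the analytic hypersurface $\{\hat f=1\}$. The Hessian of $\hat f$ is positive definite, because the support of $f$ spans $\R^d$. So the curvature at $t$ is strictly positive.

As $t\in\partial\Kb$ was arbitrary, the Gauss map of $\partial\Kb$ is an analytic diffeomorphism onto $\mathbb S^{d-1}$. Let $s(x)\in\partial\Kb$ be the point with outer normal $x/|x|$. Then $\xi_\beta(x)=s(x)\cdot x$ is analytic on $\R^d\setminus\{0\}$. The unit ball of $\xi_\beta$ is strictly convex because its polar $\Kb$ is smooth. \qed

\subsection{Proof of the OZ formula}
By compactness it suffices to prove \eqref{oz} when $s=s(x)$ is in a small neighbourhood of $t$. After permuting and reflecting coordinates we may assume $\partial_1\hat f(t)>0$. Then $x_1\ge c|x|$. Write $z=(z_1,z')$. Near $t$, the equation $\hat f(z)=1$ has a holomorphic solution $z_1=\lambda(z')$. By the previous subsection, $s_1=\lambda(s')$, $x'=-x_1\nabla\lambda(s')$, and $A(s)=-\mathrm{Hess}\,\lambda(s')$ is positive definite.

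The function $f(x)e^{t\cdot x}$ is a probability distribution whose support generates $\Z^d$. So $\hat f(t+i\theta)\ne1$ for $\theta\in[-\pi,\pi]^d\setminus\{0\}$. We can therefore choose $\delta>0$, then a small ball $\Theta\subset\R^{d-1}$ around $0$, and then $\delta'\in(0,\delta)$, so that the following holds for all $s$ close to $t$ and $z'=s'+i\theta'$.
\begin{itemize}
\item For $\theta'\in\Theta$, the only zero of $1-\hat f(\cdot,z')$ in the strip $|\operatorname{Re}z_1-t_1|\le\delta$, modulo $2\pi i$, is the simple zero $\lambda(z')$. It is within $\delta/2$ of $t_1$.
\item For $\theta'\in[-\pi,\pi]^{d-1}\setminus\Theta$, $1-\hat f(\cdot,z')$ is bounded away from zero in the strip $|\operatorname{Re}z_1-t_1|\le\delta'$.
\end{itemize}
We also require $|s-t|<\min\{\delta',\nu\}/2$. By \eqref{renewal} and Fourier inversion,
\[
G(x)-g(x)=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{\hat f_L(z)\hat f_R(z)}{1-\hat f(z)}\,e^{-z\cdot x}\,d\theta,\qquad z=(t_1-\delta',s')+i\theta .
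\]
Move $\operatorname{Re}z_1$ to $t_1+\delta$ for $\theta'\in\Theta$, and to $t_1+\delta'$ otherwise. In the first case we cross the pole, because $|\hat f(z)|\le\hat f(\operatorname{Re}z)$ forces $\operatorname{Re}\lambda(z')\ge s_1$. The shifted integrals and $g(x)$ are $O(e^{-s\cdot x-c|x|})$. Hence
\[
e^{\xi_\beta(x)}G(x)=\frac1{(2\pi)^{d-1}}\int_\Theta h(s'+i\theta')\,e^{-x_1\psi_s(\theta')}\,d\theta'+O(e^{-c|x|}),
\]
where $h(z')=(\hat f_L\hat f_R/\partial_1\hat f)(\lambda(z'),z')$ and
\[
\psi_s(\theta')=\lambda(s'+i\theta')-\lambda(s')-i\theta'\cdot\nabla\lambda(s')=\tfrac12\,\theta'\cdot A(s)\theta'+O(|\theta'|^3).
\]
As $\Theta$ is small, $\operatorname{Re}\psi_s\ge c|\theta'|^2$ on $\Theta$. Rescale $\theta'$ by $\sqrt{x_1}$ and expand. The terms of relative order $x_1^{-1/2}$ are odd and integrate to zero. Uniformly in $s$ we obtain
\[
G(x)=\frac{h(s')}{(2\pi x_1)^{(d-1)/2}\sqrt{\det A(s)}}\;e^{-\xi_\beta(x)}\bigl(1+O(|x|^{-1})\bigr).
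\]
This is \eqref{oz}, with an amplitude that is positive and analytic in $x/|x|$. The amplitudes obtained from different $t$ agree where both are defined, since they are continuous and determined by $G$ in rational directions. Theorem~\ref{A} is proved. \qed

\section{Coarse graining of the plus phase}\label{S:cg}

In this section we prove Proposition~\ref{p:input}. From Section~\ref{S:ren} we use only the definitions and the inequality ``$\ge$'' in \eqref{red}. For nearest neighbour interactions, the conclusions we need about the FK measure follow from \cite{Pi,Bo,DGR}. Subsections~\ref{s:surf} and~\ref{s:uniq} follow the strategy of \cite{Bo,Se}. The merging argument in Subsection~\ref{s:merge} goes back to Benjamini and Tassion \cite{BT}, and we combine it with a square root estimate in the spirit of \cite{AKN}. Sprinkling is also used to derive mixing from double currents in \cite{GPPS}.

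We write $\phi^0_\Lambda$ and $\phi^1_\Lambda$ for the free and wired FK measures. Let $\mathbf P_H^A$ be the law of the random current with sources $A$ on a finite graph $H$. We use two facts about currents \cite{ADS,DC}. First, the trace of a current is the union of its set $\eta$ of odd edges and an independent Bernoulli configuration with parameters $1-1/\cosh\beta_e$. The law of $\eta$ is proportional to $\one_{\partial\eta=A}\prod_{e\in\eta}\tanh\beta_e$. Second, for a subgraph $H'\subset H$ and a set $U$ of vertices of $H'$, the switching lemma gives
\begin{equation}\label{switch}
\langle\sigma_{A\triangle U}\rangle_H\,\langle\sigma_U\rangle_{H'}=\langle\sigma_A\rangle_H\ \mathbf P_H^A\otimes\mathbf P_{H'}^\emptyset(\mathcal F_U).
\end{equation}
Here $\sigma_U=\prod_{u\in U}\sigma_u$, and $\mathcal F_U$ is the event that each cluster of the sum of the two currents, restricted to $H'$, contains an even number of points of $U$.

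We also use the theorem of \cite{LSS}. If each block has a property with conditional probability close to one, given the states of all blocks beyond a fixed distance, then the blocks with this property dominate independent site percolation of density close to one.

\subsection{A surface order bound}\label{s:surf}

\begin{lem}\label{l:surf}
For every $\beta>\beta_c$ there is $c>0$ such that, for all large $n$ and $1\le\ell\le n$,
\[
\phi^0_{\Lambda_{6n}}\bigl(\text{no vertex of $[0,\ell)^d$ has an $n$-arm}\bigr)\le e^{-c\ell^{d-1}}.
\]
\end{lem}

\begin{proof}
Let $\Omega=\Lambda_{4n}\setminus\Lambda_n$. Redirect each edge $e$ leaving $\Omega$ to a ghost vertex $\mathfrak g$, with coupling $h\beta_e$, and let $\phi^h$ be the FK measure on this graph. It is free for $h=0$ and wired for $h=1$. Let $\cD$ be the event that no open path of non-ghost edges joins $\Lambda_{2n}$ to the complement of $\Lambda_{3n}$. It depends only on the \emph{middle} edges, those touching $\Lambda_{3n}\setminus\Lambda_{2n}$.

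\step1 \emph{Wired boundary conditions.} This is the argument of Lebowitz and Pfister \cite{LP}. Let $Z$ and $\langle\cdot\rangle$ refer to plus boundary conditions on $\Omega$. Let $Z'$ and $\langle\cdot\rangle'$ refer to minus spins on $\Lambda_n$ and plus spins outside $\Lambda_{4n}$. Then $\phi^1(\cD)\le Z'/Z$. Lebowitz's inequality \cite{Le} states that
\[
\langle\sigma_u\sigma_v\rangle-\langle\sigma_u\sigma_v\rangle'\ge\bigl|\langle\sigma_u\rangle\langle\sigma_v\rangle'-\langle\sigma_u\rangle'\langle\sigma_v\rangle\bigr|.
\]
The right side is at least $(\langle\sigma_0\rangle_\beta^+)^2|\varphi(u)-\varphi(v)|$, where $\varphi(u)=\langle\sigma_u\rangle'/\langle\sigma_u\rangle$. The function $\varphi$ equals $-1$ on $\Lambda_n$ and $1$ outside $\Lambda_{4n}$, and these two sets are joined by $cn^{d-1}$ edge-disjoint paths. Hence $\frac d{d\beta}\log(Z/Z')\ge c(\langle\sigma_0\rangle_\beta^+)^2n^{d-1}$. Integrating from $0$ to $\beta>\beta_c$, we get $\phi^1(\cD)\le e^{-cn^{d-1}}$.

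\step2 \emph{Comparison of boundary conditions.} Let $\Omega'$ be the graph without the middle edges. Sums below are over the ghost edges $e=u\mathfrak g$, and the ghost has spin $+$. Differentiating in the Edwards--Sokal coupling, and then using monotonicity in the middle edges,
\[
-\frac d{dh}\log\phi^h(\cD)=\sum_e\beta_e\bigl(\langle\sigma_u\rangle_\Omega-\langle\sigma_u\mid\cD\rangle_\Omega\bigr)\le\sum_e\beta_e\bigl(\langle\sigma_u\rangle_\Omega-\langle\sigma_u\rangle_{\Omega'}\bigr).
\]
By \eqref{switch}, the last difference is at most $\langle\sigma_u\rangle_\Omega\,\mathbf P_\Omega^{\{u,\mathfrak g\}}(u\text{ is not connected to }\mathfrak g\text{ in }\Omega')$. On this event the current on $e$ is zero. Setting it to one multiplies the weight by $h\beta_e$ and removes the sources. Consider the cluster of $u$ in $\Omega'\setminus\{\mathfrak g\}$ for the new current. Its only open ghost edge is $e$. By parity, it contains an odd path from $u$ to an endpoint of a middle edge. Therefore
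\begin{equation}\label{deriv}
-\frac d{dh}\log\phi^h(\cD)\le\min\bigl\{Cn^{d-1},\ h^{-1}\mathbf E^\emptyset_\Omega[\cN]\bigr\}.
\end{equation}
Here $\cN$ counts the clusters in $\Omega'\setminus\{\mathfrak g\}$ that contain an odd path crossing, up to distance $R$, one of the layers $\Lambda_{2n}\setminus\Lambda_n$ and $\Lambda_{4n}\setminus\Lambda_{3n}$.

\step3 \emph{We have $\mathbf E^\emptyset_\Omega[\cN]=o(n^{d-1})$, uniformly in $h$.} Condition on the odd edges and consider one layer. It contains $k\ge cn$ shells $\{r\le|z|_\infty<r+R\}$ whose $R$-neighbourhoods are disjoint and lie in the layer. Every odd crossing visits every shell. Add the Bernoulli edges in these neighbourhoods one shell at a time. Let $\cN_i$ be the number of clusters containing an odd crossing after $i$ steps. It is non-increasing, and $\cN_0\le Cn^{d-1}$.

Fix $\delta>0$. Split each shell into at most $\delta n^{d-1}/2$ cells of diameter at most $C(\delta)$. If $\cN_i\ge\delta n^{d-1}$, we can form $\delta n^{d-1}/4$ disjoint pairs of these clusters, the two members of each pair visiting a common cell of the next shell. Each pair is joined with probability at least $c(\delta)$. Summing the expected decrements gives $k\,c(\delta)\,\delta\,\mathbf P(\cN_k\ge\delta n^{d-1})\le C$, which proves the claim.

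\step4 Integrating \eqref{deriv} over $h\in[0,1]$ gives $\phi^0(\cD)\le e^{o(n^{d-1})}\phi^1(\cD)$. By monotonicity in the domain, $\phi^0_{\Lambda_{4n}}(\cD)\le e^{-cn^{d-1}}$. Cover $\Lambda_{2n}\setminus\Lambda_{2n-R}$ by $C(n/\ell)^{d-1}$ cubes of side $\ell$ contained in $\Lambda_{2n}$. By the FKG inequality, one of these cubes is disconnected from the complement of $\Lambda_{3n}$ with probability at most $e^{-c\ell^{d-1}}$. Translate this cube to the origin and enlarge the domain.
\end{proof}

\subsection{Merging of large clusters}\label{s:merge}
Put $s=\sqrt n$ and $\ell=\lceil(\log n)^{3/4}\rceil$. Then $C^\ell=n^{o(1)}$, while $e^{-c\ell^{d-1}}$ is smaller than any power of $n$ because $d\ge3$. Call a cluster \emph{large} if it has at least $s$ vertices.

\begin{lem}\label{l:merge}
Let $\eta$ be a fixed set of edges of $\Lambda_{3n}$. Let $\upsilon$ be a Bernoulli configuration on $\Lambda_{3n}$ with parameters in a fixed compact subset of $(0,1)$. Let $\alpha(\eta)$ be the maximum, over cubes $Q\subset\Lambda_{2n}$ of side $\ell$, of the probability that $Q$ meets no large cluster of $\eta\cup\upsilon$. Then all large clusters of $\eta$ meeting $\Lambda_n$ are connected in $\eta\cup\upsilon$, except with probability $Cn^d\sqrt{\alpha(\eta)}+Ce^{-n^c}$.
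\end{lem}

\begin{proof}
We may assume that $n$ is large.

\step1 \emph{Lowering the parameters.} Let $\upsilon^-$ be Bernoulli with all parameters lowered by $s^{-0.55}$. Whether $Q$ meets a large cluster is decided by an exploration of at most $C\ell^ds$ edges. The likelihood ratio of $\upsilon^-$ to $\upsilon$ along this exploration has second moment at most $(1+Cs^{-1.1})^{C\ell^ds}\le2$. By the Cauchy--Schwarz inequality, every $Q$ meets a large cluster of $\eta\cup\upsilon^-$, except with probability $Cn^d\sqrt{\alpha(\eta)}$.

\step2 \emph{Bridges.} For each $u,v\in\Lambda_{2n}$ with $|u-v|_\infty\le2\ell$ fix a path of at most $C\ell$ edges from $u$ to $v$, called a \emph{bridge}. In each of $m=\lceil2d\log_2n\rceil$ rounds, add every bridge to $\upsilon^-$ independently with probability $s^{-0.6}$.

The result is stochastically dominated by $\upsilon$. Indeed, add a single random bridge to a Bernoulli configuration with parameters bounded below, and reveal its edges one by one. At each stage, the conditional probability that the bridge was added is at most $C^\ell s^{-0.6}$. So adding the bridge is dominated by raising the parameters of its edges by this amount. Over all bridges and rounds, each parameter is raised by at most $n^{o(1)}s^{-0.6}\le s^{-0.55}$. The event in the lemma is increasing in $\upsilon$, so we may work with $\upsilon^-$ and the bridges.

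\step3 \emph{Halving.} Fix $\upsilon^-$ in the good event of Step~1. A \emph{class} is a union of large clusters of $\eta\cup\upsilon^-$. Initially each such cluster is a class, and two classes merge when a bridge with one endpoint in each is added. Take cubes $\Lambda_{2n}\supset D_0\supset\dots\supset D_m\supset\Lambda_n$ made of cells of a fixed grid of mesh $\ell$, with $D_{k+1}$ at distance more than $Rs$ from the complement of $D_k$. Let $N_k$ be the number of classes meeting $D_k$ after $k$ rounds.

Suppose that after $k$ rounds at least two classes meet $D_{k+1}$, and consider one of them. Let $U$ be the set of cells of $D_k$ that it meets, and $U'$ the set of cells of $D_k$ met by other classes. Then $U\cup U'$ contains every cell of $D_k$, and $|U|,|U'|\ge s/\ell^d$. Either $|U\cap U'|\ge s/(2\ell^d)$, or we apply the isoperimetric inequality in $D_k$ to $U\setminus U'$. In both cases there are at least $c(s/\ell^d)^{2/3}$ pairs of equal or adjacent cells in $U\times U'$.

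Each pair provides a bridge from our class to another class meeting $D_k$. One of these bridges is added in the next round, except with probability $e^{-s^{0.06}}$. Outside an event of probability $Cmn^de^{-s^{0.06}}$, we therefore have $N_{k+1}\le\max\{1,N_k/2\}$ for all $k$. Since $N_0\le2^m$, this gives $N_m\le1$.
\end{proof}

\subsection{Local uniqueness}\label{s:uniq}

\begin{lem}\label{l:uniq}
Let $u,v\in\Lambda_n$. Under any FK boundary conditions on $\Lambda_{3n}$, the probability that $u$ and $v$ are both connected to the complement of $\Lambda_{2n}$, but not to each other inside $\Lambda_{2n}$, is at most $Ce^{-cn}$.
\end{lem}

\begin{proof}
Fix $\beta'\in(\beta_c,\beta)$. On any finite subgraph, the free FK measure at $\beta$ dominates $\tilde\omega\cup\upsilon$, where $\tilde\omega$ is the free FK configuration at $\beta'$ and $\upsilon$ is an independent Bernoulli configuration of small fixed density. To see this, split each edge into two parallel edges with couplings $\beta'J$ and $(\beta-\beta')J$, and use finite energy on the second.

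Use blocks of a large side $k$. Call $b$ \emph{linked} if it contains a vertex with a $k$-arm in $\tilde\omega$, and all vertices of $\Lambda_{2k}(kb)$ with such an arm are connected by $\tilde\omega\cup\upsilon$ inside $\Lambda_{6k}(kb)$. Apply Lemma~\ref{l:merge} with $n=2k$ and $\eta=\tilde\omega$. By Lemma~\ref{l:surf} at $\beta'$, $\alpha(\tilde\omega)=0$ with probability tending to one. So $b$ is linked with probability tending to one as $k\to\infty$, uniformly in the boundary conditions on $\Lambda_{11k}(kb)$.

Fix a large $k$. For any $r$, choose $i$ with $r+12k<ik\le r+13k$. The boxes $\Lambda_{11k}(kb)$ with $|b|_\infty=i$ lie in the shell $\Lambda_{r+30k}\setminus\Lambda_r$. These blocks form $2d$ boxes of dimension $d-1\ge2$. By \cite{LSS} and the Peierls argument, any two of them are joined by linked blocks with probability at least $c$. Hence, under the free measure at $\beta$ in the shell, any two of them are joined by an open path with probability at least $c$, uniformly in $r$.

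Now reveal the edges inside $\Lambda_r$, for $r=n,n+30k,\dots$ Suppose that $u$ and $v$ are both connected inside $\Lambda_r$ to vertices having an edge that leaves $\Lambda_r$. Repeating the step of such an edge leads into the bulk of the shell. So each of the two vertices can be joined to all vertices of one of the above blocks by opening a bounded number of unrevealed edges of $\Lambda_{r+30k}$. By monotonicity and the FKG inequality, $u$ and $v$ are connected inside $\Lambda_{r+30k}$ with conditional probability at least $c$. There are $cn$ such trials.
\end{proof}

We record two consequences. First,
\begin{equation}\label{good}
\bP(b\text{ is good for }\omega)\to1\quad\text{as }L\to\infty,
\end{equation}
uniformly in the boundary conditions on $\Lambda_{10L}(Lb)$. Indeed, let $n=\lfloor\sqrt L/4\rfloor$. By Lemmas~\ref{l:surf} and~\ref{l:uniq}, with high probability the following holds for all $z\in\Lambda_{3L}(Lb)$: some vertex of $\Lambda_{n-1}(z)$ has a $\sqrt L$-arm, and all such vertices of $\Lambda_n(z)$ are connected inside $\Lambda_{2n}(z)$. Chaining over neighbouring $z$ gives \eqref{good}.

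Second, in infinite volume,
\begin{equation}\label{finite}
\bP(0\text{ has an $n$-arm in $\omega$, and its cluster is finite})\le Ce^{-cn}.
\end{equation}
Indeed, except with probability $Ce^{-ck}$, some vertex of $\Lambda_{k/2}$ has a $4k$-arm, and $0$ is connected to this vertex if $0$ has a $k$-arm. So $0$ has a $k$-arm but no $2k$-arm with probability at most $Ce^{-ck}$. Sum over $k=n,2n,4n,\dots$

\subsection{Mixing}

\begin{lem}\label{l:mix}
For every edge $e=uv$ at the origin and every $k$, $\phi^1_{\Lambda_n}(\omega_e)-\phi^0_{\Lambda_n}(\omega_e)=O(n^{-k})$.
\end{lem}

\begin{proof}
Let $\Lambda=\Lambda_{3n}$. Let $\Lambda^+$ be the graph obtained by adding a ghost vertex that represents plus boundary conditions. The probability that $e$ is open is $(1-e^{-2\beta_e})(1+\langle\sigma_e\rangle)/2$. It therefore suffices to bound $\langle\sigma_e\rangle_{\Lambda^+}-\langle\sigma_e\rangle_\Lambda$. Let $\mathbf P=\mathbf P^\emptyset_{\Lambda^+}\otimes\mathbf P^\emptyset_\Lambda$. A \emph{current cluster} is a cluster of the sum of the two currents restricted to $\Lambda$.

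\step1 \emph{Large current clusters are everywhere.} We claim that for each cube $Q\subset\Lambda_{2n}$ of side $\ell$,
\begin{equation}\label{dense}
\mathbf P(Q\text{ meets no large current cluster})\le Cne^{-c\ell^{d-1}}.
\end{equation}
Give independent fair signs to the current clusters, and call the resulting spin configuration $\tau$. By \eqref{switch} with $A=\emptyset$, the mean of $\tau_U$ is $\langle\sigma_U\rangle_{\Lambda^+}\langle\sigma_U\rangle_\Lambda$ for every $U\subset\Lambda$. So $\tau$ has the law of the product $\sigma\sigma'$ of independent plus and free Ising configurations in $\Lambda$ (compare \cite{DLQ}). Let $\omega,\omega'$ be their FK configurations.

Use blocks of an auxiliary large side $L$. Let $\mathcal T_b$ be the sign of the sum of $\tau$ over a grid of mesh $20\sqrt L$ in $B_b$. Call $b$ \emph{fine} if it is good for $\omega$ and $\omega'$, and $\mathcal T_b$ is the product of the spins of the two giants. Adjacent fine blocks have the same $\mathcal T_b$.

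By Lemma~\ref{l:surf} with $\ell=1$, the grid points having a $\sqrt L$-arm in both $\omega$ and $\omega'$ dominate independent trials with a success probability that does not depend on $L$. In a block that is good for both, each such point contributes the product of the giants' spins. The other grid points contribute independent fair signs, determined by $\chi$ and $\chi'$ once the giants' spins are prescribed. Apply the law of large numbers for each of the four possible prescriptions, together with \eqref{good}. It follows that $\{b\text{ is fine}\}$ contains an event determined by $(\omega,\omega',\chi,\chi')$ in $\Lambda_{4L}(Lb)$ whose probability tends to one, uniformly in the boundary conditions on $\Lambda_{10L}(Lb)$. For a fixed large $L$, the fine blocks in $\Lambda_{5n/2}$ thus dominate site percolation of density close to one.

For such a percolation, a cube of side $l$ contains a cluster covering more than $3/4$ of it, except with probability $Ce^{-cl^{d-1}}$ \cite[Theorem~1.1]{DP}. Take a maximal cube of blocks $Q_1\subset Q$. Translate it one block at a time, up to a cube $Q_2$ at distance just over $Rs$ from $Q$. The clusters of consecutive translates intersect. So, except with probability $Cne^{-c\ell^{d-1}}$, $\mathcal T_b$ takes one and the same non-zero value on more than $3/4$ of $Q_1$ and of $Q_2$. Call this event $\mathcal A$. It depends on $\tau$ only.

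If $Q$ meets no large current cluster, reverse the signs of all current clusters meeting $Q$. This preserves the measure, reverses $\mathcal T$ on $Q_1$ and leaves it unchanged on $Q_2$. It therefore maps $\mathcal A$ into its complement. So the probability in \eqref{dense} is at most twice that of $\mathcal A^c$, which proves the claim.

\step2 By \eqref{switch},
\[
\langle\sigma_e\rangle_{\Lambda^+}-\langle\sigma_e\rangle_\Lambda=\langle\sigma_e\rangle_{\Lambda^+}\,\mathbf P^{\{u,v\}}_{\Lambda^+}\otimes\mathbf P^\emptyset_\Lambda(u,v\text{ lie in different current clusters}).
\]
Let $\eta$ be the union of the odd edges of the two currents, restricted to $\Lambda$. The current clusters are those of $\eta\cup\upsilon$, with $\upsilon$ independent and Bernoulli. Only configurations in which $\eta$ does not connect $u$ to $v$ contribute. By parity, $u$ and $v$ are then both joined by $\eta$ to the boundary of $\Lambda$. So their $\eta$-clusters are large, and Lemma~\ref{l:merge} applies.

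Now add $e$ to the odd edges of the first current. This injective map removes the sources, multiplies the weight by $\tanh\beta_e$, and leaves $\alpha(\eta)$ unchanged, since $e$ joins two large clusters. Hence
\[
\langle\sigma_e\rangle_{\Lambda^+}-\langle\sigma_e\rangle_\Lambda\le Cn^d\,\mathbf E\bigl[\sqrt{\alpha(\eta)}\,\bigr]+Ce^{-n^c}.
\]
By \eqref{dense}, $\mathbf E[\alpha(\eta)]\le Cn^{d+1}e^{-c\ell^{d-1}}$. Jensen's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:input}}
By Lemma~\ref{l:mix} and the monotone coupling, the law of $\omega$ in $\Lambda_{4n}$, under any boundary conditions on $\Lambda_{10n}$, is within total variation distance $O(n^{-k})$ of its infinite volume law, for every $k$.

Define $\sigma^{(n)}_u$ to be $+$ if $u$ has an $n$-arm. Otherwise let it be the sign $\chi$ of the first vertex of the cluster of $u$. This is a function of $(\omega,\chi)$ in $\Lambda_{n+R}(u)$. In infinite volume it differs from $\sigma_u$ with probability at most $Ce^{-cn}$, by \eqref{finite}. Taking $n=\lfloor|x|_\infty/100\rfloor$ and using the total variation bound, we get $G(x)=O(|x|^{-k})$ for every $k$.

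If $b$ is good for $\omega$ and its giant has spin $+$, then $\sigma=\sigma^{(\sqrt L)}$ on $\Lambda_{3L}(Lb)$. So $\{b\in\Bad\}$ is contained in the following event: $b$ is not good for $\omega$ or for $\omega'$, or the pair $(\sigma^{(\sqrt L)},\sigma'^{(\sqrt L)})$ has a red path from $B_b$ to the complement of $\Lambda_{2L}(Lb)$. This event is determined by $(\omega,\omega',\chi,\chi',\zeta)$ in $\Lambda_{4L}(Lb)$. By \eqref{good}, \eqref{finite} and the inequality ``$\ge$'' in \eqref{red}, its infinite volume probability is at most
\[
o(1)+L^d\sum_{|x|_\infty\ge L}G(x)=o(1).
\]
By the total variation bound, the same holds uniformly in the boundary conditions on $\Lambda_{10L}(Lb)$. \qed

\end{document}
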